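\documentclass[12pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\ara}{\operatorname{ara}}
\newcommand{\arah}{\operatorname{ara}_h}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\kbar}{\overline k}
\newcommand{\fpbar}{\overline{\F}_p}

\begin{document}

\title{Arithmetical rank and finite coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The arithmetical rank of an ideal is the least number of equations which define its zero set. We show that it is not computable in positive characteristic, over finite fields as well as over their algebraic closures. The proof works over every field and applies already to edge ideals of graphs. For graphs with $N$ vertices, the arithmetical rank cannot even be approximated within $N^{1/3}$, and the degrees of optimal equations obey no recursive bound. Over $\fpbar$, the problem remains undecidable for unions of linear subspaces of one fixed projective space. These results come from a gluing lemma for systems of equations, from purity for the \'etale fundamental group, and from the fact that no algorithm separates contractible complexes from complexes with a non-trivial finite covering.
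\end{abstract}

\maketitle

\section{Introduction}

Counting the equations needed to define an algebraic set is one of the oldest problems of algebraic geometry (see \cite{lysurvey}). Let $k$ be a field and $I\subset k[x_1,\dots,x_N]$ an ideal. The arithmetical rank $\ara I$ is the least $c$ for which there are polynomials $f_1,\dots,f_c$ with
$$
\sqrt{I}=\sqrt{(f_1,\dots,f_c)}.
$$
If $I$ is homogeneous and the $f_i$ are required to be homogeneous, we write $\arah I$. This is the number of hypersurfaces needed to cut out the associated projective set. Clearly $\ara I\leq\arah I$.

Upper bounds are obtained by constructing equations, and $N$ equations always suffice \cite{eiev}. Lower bounds usually come from the coherent or the \'etale cohomology of the complement of the zero set (see \cite{brsc} and, for subspace arrangements, \cite{yan,tsva}). In positive characteristic, the Frobenius map helps to construct equations, as in the theorem of Cowsik and Nori on affine curves \cite{cono}. But none of these methods determines the arithmetical rank in general. A search through all polynomials will eventually confirm a true inequality $\ara I\leq c$, but it will never refute a false one. Is there an algorithm which computes $\ara I$? To our knowledge, the literature contains neither such an algorithm nor a proof that none exists, not even for monomial ideals. (For a recent undecidability result on a different invariant of polynomial ideals see \cite{bhk}.)

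We show that there is no such algorithm, whatever the field. Our main concern is positive characteristic, where the topology of the complex numbers is not available.

Our basic tool is Lemma \ref{key}. It gives conditions under which a new component can be attached to an algebraic set without increasing the number of equations. We apply it to an arrangement $Z(K)\subset k^N$ of linear subspaces, glued according to the face poset of a finite simplicial complex $K$. If $K$ is $(e-1)$-connected and the subspaces are large enough, then $Z(K)$ is defined by $N-e$ homogeneous equations (Theorem \ref{upper}). If $K$ has a non-trivial finite covering, then at least $N-2$ equations are needed (Theorem \ref{lower}). We use this contrast in three situations.

\begin{exa} (edge ideals)
The edge ideal $I(G)$ of a graph $G$ with vertices $1,\dots,N$ is generated by the products $x_ix_j$, where $ij$ is an edge. For every squarefree monomial ideal, Lyubeznik showed that the projective dimension of the quotient ring is a lower bound for the arithmetical rank \cite{lymon}. The bound is attained for many families, see for instance \cite{bate,batepol,kimura}, but not always \cite{yan}. One may still hope for some other combinatorial formula. We will prove that, over any field, no algorithm computes $\ara I(G)$ or $\arah I(G)$, even if an error of $N^{1/3}$ is allowed (Theorem \ref{mainedge}).
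\end{exa}

\begin{exa} (degrees of equations)
The equations which realize the arithmetical rank often have much larger degree than the generators of the ideal. We will prove that, for edge ideals in $N$ variables over any field, these degrees are not bounded by any recursive function of $N$ (Corollary \ref{maindegree}).
\end{exa}

\begin{exa} (subspace arrangements)
In the first two examples the number of variables grows. This is not essential. We will prove that it is undecidable whether a finite union of linear subspaces of $\bP^{719}$ over $\fpbar$ is the intersection of $717$ hypersurfaces (Theorem \ref{mainfixed}).
\end{exa}

All three applications also need a result from algorithmic group theory. The unsolvability of the triviality problem for finitely presented groups is not enough, since our lower bound sees only finite coverings. Bridson and Wilton, building on work of Slobodskoi \cite{slobodskoi}, proved that the existence of a non-trivial finite quotient is undecidable \cite{brwi}. This statement is not enough either, since our upper bound needs a fundamental group which is actually trivial. We need that no algorithm \emph{separates} trivial groups from groups with a non-trivial finite quotient. We give a short proof of this, using Steinberg groups and a theorem of Gurevich on semigroups (Theorem \ref{insep}).

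Section \ref{sec:key} contains the key lemma. In Section \ref{sec:exp} we turn connectivity into a combinatorial property to which the lemma can be applied. The upper and the lower bound are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and the separation theorem in Section \ref{sec:insep}. Edge ideals are treated in Section \ref{sec:edge} and arrangements in a fixed space in Section \ref{sec:fixed}.

\section{The key lemma}\label{sec:key}

Let $k$ be a field with algebraic closure $\kbar$, and let $W$ be a finite dimensional $k$-vector space. A \emph{form} is a homogeneous polynomial on $W$ of positive degree with coefficients in $k$. The zero polynomial counts as a form of any positive degree. A \emph{cone} is the common zero set $V(f_1,\dots,f_c)\subset W\otimes\kbar$ of some forms. We regard linear subspaces of $W$ as cones. For a cone $L$ we denote by $I(L)$ the ideal of polynomials over $k$ which vanish on $L$. Replacing a form by one of its powers does not change a zero set, and we often do this to adjust degrees.

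For cones $Y\subset L$, we say that $Y$ is \emph{cut out of $L$ by $s$ forms} if $Y=L\cap V(h_1,\dots,h_s)$. The same then holds for all larger $s$. If $L=W$, we say that $Y$ is \emph{defined} by $s$ forms. With $s$ minimal, we put
$$
\delta(Y,L)=\dim L-s.
$$

\begin{lem}\label{key}
Let $Y,L\subset W$ be cones. Suppose that $Y$ is defined by $c$ forms, that $L$ is defined by $m$ forms, and that $Y\cap L$ is cut out of $L$ by $s$ forms. If
$$
c\geq s+\max\{m,\dim L\},
$$
then $Y\cup L$ is defined by $c$ forms.
\end{lem}

The proof has two steps. In the first, we make most of the equations of $Y$ vanish on $L$.

\begin{lem}\label{rows}
Under the assumptions of Lemma \ref{key}, there are forms with $Y=V(f_1,\dots,f_c)$ such that $f_{s+1},\dots,f_c$ vanish on $L$.
\end{lem}

\begin{proof}
We start with forms $f_1,\dots,f_c$ of equal degree which define $Y$. Let $P$ be the kernel of the map
$$
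k[T_1,\dots,T_c]\longrightarrow k[W]/I(L),\qquad T_i\mapsto f_i.
$$
The image has dimension at most $\dim L$. Hence the homogeneous ideal $P$ has height at least $c-\dim L\geq s$. By graded prime avoidance, which is valid over any field, $k[T_1,\dots,T_c]$ has a homogeneous system of parameters $\phi_1,\dots,\phi_c$ with $\phi_1,\dots,\phi_s\in P$. The forms $\phi_i(f_1,\dots,f_c)$ again define $Y$. So we may assume that $f_1,\dots,f_s$ vanish on $L$.

Write $Y\cap L=L\cap V(h_1,\dots,h_s)$. This set now also equals $L\cap V(f_{s+1},\dots,f_c)$. By the Nullstellensatz, for $i\leq s$ and all large $\alpha$ there are homogeneous relations
$$
h_i^{\alpha}\equiv\sum_{j>s}a_{ij}f_j \pmod{I(L)}.
$$
We choose $\alpha$ such that $\deg h_i^\alpha=\deg f_i^{\beta_i}$ for integers $\beta_i$, and we replace $f_i$ by $f_i^{\beta_i}+\sum_{j>s}a_{ij}f_j$ for $i\leq s$. The common zero set is still $Y$, and now $L\cap V(f_1,\dots,f_s)=Y\cap L$.

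Therefore, for $j>s$ there are homogeneous relations $f_j^{\gamma}\equiv\sum_{i\leq s}b_{ji}f_i$ modulo $I(L)$. Replacing $f_j$ by $f_j^\gamma-\sum_{i\leq s}b_{ji}f_i$ gives the claim.
\end{proof}

The second step is a determinant construction, which we adapt from Barile and Terai \cite{bate}.

\begin{lem}\label{det}
Let $f_1,\dots,f_r$, $g_1,\dots,g_r$ and $h$ be forms with $V(g_1,\dots,g_r)\subset V(f_1,\dots,f_r)$. Then $V(f_1,\dots,f_r,h)\cup V(g_1,\dots,g_r)$ is defined by $r+1$ forms.
\end{lem}

\begin{proof}
Let $a$ be a common multiple of all degrees and $b$ a large multiple of $a$. Passing to powers, we may assume that $\deg g_j=a$, $\deg h=b$, $\deg f_i=a+b$ and $f_i\in(g_1,\dots,g_r)^2$. In terms of column vectors we then have $f=Ag$, where the entries of the $r\times r$ matrix $A$ have degree $b$ and lie in $(g_1,\dots,g_r)$. Let $E$ be the unit matrix. We claim that the $r+1$ homogeneous equations
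$$
(A+hE)\,g=0,\qquad \det(A+hE)-h^r=0
$$
define the union.

At a point where $g=0$, we have $A=0$ and all equations hold. Now consider a point where $g\neq0$. If the equations hold, then $A+hE$ is singular, so $h=0$ and $f=Ag=0$. Conversely, if $f=0$ and $h=0$, then $Ag=0$, so $\det A=0$ and the equations hold.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Choose $f_1,\dots,f_c$ as in Lemma \ref{rows}. For $0\leq i\leq s$ put
$$
Y_i=V(f_1,\dots,f_i,f_{s+1},\dots,f_c)\cup L.
$$
We show that $Y_i$ is defined by $c-s+i$ forms. For $i=0$ this holds because $L\subset V(f_{s+1},\dots,f_c)$. Suppose it holds for some $i<s$. We have $L\subset Y_i$, and $L$ is also defined by $c-s+i$ forms, since $c-s\geq m$. By Lemma \ref{det}, the cone $Y_{i+1}=(Y_i\cap V(f_{i+1}))\cup L$ is defined by $c-s+i+1$ forms. Finally, $Y_s=Y\cup L$.
\end{proof}

Taking $c=\dim W-e$, $m=\dim W-\dim L$ and $s=\dim L-e$, we obtain the version which is used below.

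\begin{cor}\label{glue}
Let $L\subset W$ be a cone which is defined by $\dim W-\dim L$ forms, and suppose that $2\dim L\leq\dim W$. Let $Y\subset W$ be a cone. If $\delta(Y,W)\geq e$ and $\delta(Y\cap L,L)\geq e$, then $\delta(Y\cup L,W)\geq e$.
\end{cor}

\section{Connectivity and expansions}\label{sec:exp}

All simplicial complexes are finite, have at least one vertex unless they are the boundary of a vertex, and contain the empty set as a face. We write $X^{(j)}$ for the $j$-skeleton of $X$, and $\overline\rho$ and $\partial\rho$ for the complexes of all faces and of all proper faces of a simplex $\rho$. We abbreviate $\alpha\cup\{v\}$ and $\alpha\setminus\{v\}$ by $\alpha\cup v$ and $\alpha\setminus v$.

An \emph{expansion} adds to a complex two new simplices $\tau\neq\emptyset$ and $\sigma=\tau\cup v$, where all other faces of $\sigma$ are already present. A \emph{$j$-step} adds one new simplex of dimension at least $j$, all of whose proper faces are already present. A pair $(X',X)$ is \emph{$j$-admissible} if $X'$ is obtained from $X$ by expansions and $j$-steps. If expansions suffice, we write $X\nearrow X'$. A complex is $j$-admissible if it is so relative to one of its vertices. It is \emph{collapsible} if it is obtained from a vertex by expansions. Every complex with a vertex is $0$-admissible, and a collapsible complex is $j$-admissible for all $j$.

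A highly connected complex need not be admissible. The next theorem provides a substitute. It is a simplicial form of Whitehead's trading of cells \cite{whitehead}, with control over the faces of $K$.

\begin{thm}\label{model}
Let $e\geq 0$ and let $K$ be an $(e-1)$-connected complex. Then there are an $e$-admissible complex $\Delta$ and a simplicial homotopy equivalence $t:\Delta\to K$ such that $t^{-1}(\overline\rho)$ is collapsible for every non-empty face $\rho$ of $K$.
\end{thm}

We first collect some elementary facts. A set of simplices is \emph{$v$-paired} if with each $\alpha$ it contains both $\alpha\cup v$ and $\alpha\setminus v$.

\begin{lem}\label{elem}\hfill
\begin{enumerate}
\item If $X\subset X'$ and $X'\setminus X$ is $v$-paired for some vertex $v$, then $X\nearrow X'$.
\item If $X$ is $j$-admissible, then so is $X^{(j)}$.
\item The cone $a*A$ over a complex $A$ is collapsible. If $A$ is $j$-admissible, then so is the pair $(a*A,A)$.
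\item The properties ``$(X',X)$ is $j$-admissible'' and ``$X\nearrow X'$'' are preserved by stellar subdivisions of $X'$, and hence by barycentric subdivision.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Add the pairs $(\alpha,\alpha\cup v)$ in order of increasing dimension.

(2) Discard all simplices of dimension greater than $j$. An expansion $(\tau,\sigma)$ with $\dim\tau=j$ becomes a $j$-step.

(3) The first claim follows from (1). For the second, let $v$ be the initial vertex of $A$. Start with the expansion $(\{a\},\{a,v\})$, and then repeat the steps which build $A$, with $a$ adjoined to each simplex.

(4) We subdivide at a simplex $\rho$ of positive dimension, with new vertex $w$. Each simplex $\alpha\supset\rho$ is replaced by the set
$$
S(\alpha)=\{\gamma\cup w:\ \alpha\setminus\rho\subset\gamma\subset\alpha,\ \rho\not\subset\gamma\}.
$$
For $u\in\rho$, the set obtained from $S(\alpha)$ by removing $(\alpha\setminus u)\cup w$ is $u$-paired. It suffices to treat one step whose largest simplex $\sigma$ contains $\rho$. A $j$-step which adds $\sigma$ becomes, by (1), a sequence of expansions followed by the addition of $(\sigma\setminus u)\cup w$. This simplex has the same dimension as $\sigma$.

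Now consider an expansion $(\tau,\sigma)$ with $\sigma=\tau\cup v$. If $v\notin\rho$, then $S(\tau)\cup S(\sigma)$ is $v$-paired and (1) applies. If $v\in\rho$, then $\tau$ is not subdivided. We first add $S(\sigma)\setminus\{\tau\cup w\}$, which is $v$-paired, and then perform the expansion $(\tau,\tau\cup w)$.
\end{proof}

\begin{prop}\label{trade}
Let $j\geq0$ and let $X$ be $j$-admissible and $j$-connected. Then there are a $(j+1)$-admissible complex $\widehat X$, a simplicial map $r:\widehat X\to X$, and a subcomplex $X'\subset\widehat X$ which $r$ maps isomorphically onto $X$, with the following property. For every subcomplex $T\subset X$ with a vertex, the copy $T'\subset X'$ satisfies $T'\nearrow r^{-1}(T)$.
\end{prop}

\begin{proof}
Let $A=X^{(j)}$. Since $X$ is $j$-connected, the inclusion $A\subset X$ extends continuously to a cone $a*A$. By Zeeman's relative simplicial approximation theorem \cite{zeeman}, it extends to a simplicial map $B\to X$, where $B$ is an iterated barycentric subdivision of $a*A$ relative to $A$. Such a subdivision is a sequence of stellar subdivisions at simplices outside $A$. So $A$ is a full subcomplex of $B$. By Lemma \ref{elem}, $B$ is collapsible and $(B,A)$ is $j$-admissible.

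Let $Y$ be the union of $X$ and $B$ along $A$. It has a simplicial retraction $r:Y\to X$. The pair $(Y,X)$ is $j$-admissible. Moreover, $Y$ is $(j+1)$-admissible, since it is obtained from $B$ by adding the simplices of $X$ of dimension greater than $j$.

Let $X'$ be a disjoint copy of $X$, with $\rho'$ denoting the copy of $\rho$. We define
$$
\widehat X=\{\beta\cup\rho':\ \beta\in Y,\ \rho\in X,\ r(\beta)\cup\rho\in X\}
$$
and extend $r$ by $r(v')=v$. To pass from $T'$ to $r^{-1}(T)$, we add the vertices $y\in Y$ with $r(y)\in T$ one at a time, each with all simplices of $r^{-1}(T)$ which contain it and whose other vertices are already present. These simplices form an $r(y)'$-paired set. Hence $T'\nearrow r^{-1}(T)$.

It remains to show that $(\widehat X,Y)$ is $(j+1)$-admissible. For a complex $D$ with $X\subset D\subset Y$ put
$$
M(D)=Y\cup\{\beta\cup\rho'\in\widehat X:\ \beta\in D\},
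$$
so that $M(Y)=\widehat X$. We have $Y\nearrow M(X)$. Indeed, if the vertices $v'$ are added one at a time, the simplices which come with $v'$ form a $v$-paired set.

Now let $D$ grow from $X$ to $Y$ by expansions and $j$-steps. A new simplex $\beta$ of $D$ contributes to $M(D)$ the set
$$
N(\beta)=\{\beta\cup\rho':\ \rho\neq\emptyset,\ r(\beta)\cup\rho\in X\}.
$$
For $v\in r(\beta)$, the set $N(\beta)\setminus\{\beta\cup v'\}$ is $v'$-paired. If $\beta$ is added in a $j$-step, we first add $\beta\cup v'$, which is a $(j+1)$-step. If $(\tau,\sigma)$ is an expansion, we choose $v\in r(\tau)$ and first perform the expansion $(\tau\cup v',\sigma\cup v')$. In both cases the remaining new simplices form a $v'$-paired set, and Lemma \ref{elem}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
We use induction on $e$. For $e=0$ take $\Delta=K$. Let $e>0$ and let $t:\Delta\to K$ be a map as in the theorem for $e-1$. Then $\Delta$ is $(e-1)$-admissible and $(e-1)$-connected, so Proposition \ref{trade} gives a map $r:\widehat\Delta\to\Delta$ with $\widehat\Delta$ $e$-admissible. This map is a homotopy equivalence, since $\Delta'\nearrow\widehat\Delta$. The complex $(tr)^{-1}(\overline\rho)$ is obtained by expansions from a copy of $t^{-1}(\overline\rho)$, and so is collapsible.
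\end{proof}

\section{Arithmetical rank and connectivity}\label{sec:upper}

Let $K$ be a simplicial complex, $n$ a positive integer and $V$ a $k$-vector space of dimension $N$. An \emph{$n$-realization} of $K$ in $V$ is a family of $n$-dimensional subspaces $X_\tau\subset V$, indexed by the non-empty faces of $K$, with two properties.
\begin{itemize}
\item[(R1)] For any two faces $\sigma$ and $\rho$, the subspaces $X_\tau$ with $\tau\subset\sigma$ or $\tau\subset\rho$ are linearly independent.
\item[(R2)] For every face $\sigma$ we have $2n(2^{|\sigma|}-1)\leq N$.
\end{itemize}
For a face $\sigma$ and a subcomplex $K'\subset K$ we put
$$
L_\sigma=\bigoplus_{\emptyset\neq\tau\subset\sigma}X_\tau,\qquad Z(K')=\bigcup_{\sigma\in K'}L_\sigma .
$$
Then $L_\emptyset=0$, $\dim L_\sigma=n(2^{|\sigma|}-1)$ and $L_\sigma\cap L_\rho=L_{\sigma\cap\rho}$. In particular,
\begin{equation}\label{half}
2\dim L_\sigma\leq N,\qquad\text{and}\qquad 2\dim L_\sigma\leq\dim L_\rho\ \text{ if }\sigma\subsetneq\rho.
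\end{equation}

\begin{thm}\label{upper}
Let $k$ be any field, $e\geq1$ and $n=2e(e+1)$. If $K$ is $(e-1)$-connected, then for every $n$-realization of $K$ the cone $Z(K)$ is defined by $N-e$ forms.
\end{thm}

We cannot simply attach the subspaces $L_\sigma$ one after another, since $K$ need not be admissible. Instead, we first build a copy of the complex of Theorem \ref{model} inside $Z(K)$.

Let $t:\Delta\to K$ be as in that theorem. Let $\Sigma$ be the barycentric subdivision of $\Delta^{(e)}$. For a non-empty face $\rho$ of $K$, let $\Sigma_\rho$ be the barycentric subdivision of the $e$-skeleton of $t^{-1}(\overline\rho)$. By Lemma \ref{elem}, $\Sigma$ and all $\Sigma_\rho$ are $e$-admissible. A vertex $w$ of $\Sigma$ is a simplex of $\Delta$. So it has a \emph{type} $t(w)\in K$ and a \emph{colour} $\dim w\in\{0,\dots,e\}$. The vertices of a simplex of $\Sigma$ have distinct colours, and their types form a chain. The complex $\Sigma_\rho$ is the full subcomplex on the vertices whose type is contained in $\rho$.

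We split each $X_\tau$ into $e+1$ summands $X_{\tau,0},\dots,X_{\tau,e}$ of dimension $2e$. For each vertex $w$ of $\Sigma$ we choose a cone
$$
U_w\subset X_{t(w),\dim w}
$$
of dimension $e$, cut out of this summand by $e$ forms. We do this in such a way that the cones of different vertices in the same summand meet only at the origin. This is possible over any field. Indeed, the cones already chosen in a summand have a union of dimension at most $e$. By graded prime avoidance there is a regular sequence of $e$ forms whose only common zero on this union is the origin.

For a simplex $\beta$ of $\Sigma$ let $U_\beta$ be the product of the cones $U_w$, $w\in\beta$, inside the direct sum of their summands. For a subcomplex $\Sigma'\subset\Sigma$ let $C(\Sigma')$ be the union of the $U_\beta$ with $\beta\in\Sigma'$, and put $C=C(\Sigma)$. Then $C\subset Z(K)$. By (R1), intersections can be computed summand by summand, and we get
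\begin{equation}\label{cap}
U_\beta\cap U_\gamma=U_{\beta\cap\gamma},\qquad C\cap L_\rho=C(\Sigma_\rho).
\end{equation}

\begin{lem}\label{core}
We have $\delta(C,V)\geq e$, and $\delta(C\cap L_\rho,L_\rho)\geq e$ for every non-empty face $\rho$ of $K$.
\end{lem}

\begin{proof}
Let $(W,\Sigma')$ be $(V,\Sigma)$ or $(L_\rho,\Sigma_\rho)$. For $\beta\in\Sigma'$, the cone $U_\beta$ has dimension $e|\beta|\leq e(e+1)=n/2$, and it is defined in $W$ by $\dim W-e|\beta|$ forms. Since $\dim W\geq n$, it satisfies the assumptions on $L$ in Corollary \ref{glue}.

We build $\Sigma'$ from a vertex $w$ by expansions and $e$-steps. At the start, $\delta(U_w,W)\geq e$. Consider one step, from a subcomplex $D$ to a larger one, and let $\beta$ be the largest simplex added. Then $C(D)$ is replaced by $C(D)\cup U_\beta$. By Corollary \ref{glue}, it suffices to cut $C(D)\cap U_\beta$ out of $U_\beta$ by $e|\beta|-e$ forms.

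Let $\gamma=\beta$ for an $e$-step, and let $\gamma$ be the smaller of the two new simplices for an expansion. By \eqref{cap}, $C(D)\cap U_\beta$ consists of those points of $U_\beta$ whose component in $U_w$ vanishes for some $w\in\gamma$. For each $w\in\gamma$ choose forms $y_{w,1},\dots,y_{w,e}$ of equal degree on the summand of $U_w$, whose only common zero in $U_w$ is the origin. Since $\kbar[T]$ is a domain, $C(D)\cap U_\beta$ is cut out of $U_\beta$ by the coefficients of the polynomial
$$
\prod_{w\in\gamma}\left(y_{w,1}+y_{w,2}T+\dots+y_{w,e}T^{e-1}\right).
$$
This is the classical device behind the construction of Schmitt and Vogel \cite{scvo}. There are $e|\gamma|-|\gamma|+1$ coefficients. For an expansion, $|\gamma|=|\beta|-1\geq1$. For an $e$-step, $|\gamma|=|\beta|\geq e+1$. In both cases the number of coefficients is at most $e|\beta|-e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
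We consider pairs $(W,K')$ of two kinds. Either $W=V$ and $K'$ is a subcomplex of $K$, or $W=L_\rho$ for a non-empty face $\rho$ and $K'$ is a subcomplex of $\partial\rho$. We claim that for all such pairs
$$
\delta\big((C\cap W)\cup Z(K'),\,W\big)\geq e.
$$
The theorem is the case $(V,K)$.

We use induction on the number of faces of $K'$. For $K'=\{\emptyset\}$ the claim is Lemma \ref{core}. Otherwise let $\sigma$ be a maximal face of $K'$, and put
$$
Y=(C\cap W)\cup Z(K'\setminus\{\sigma\}).
$$
Then $Y\cap L_\sigma=(C\cap L_\sigma)\cup Z(\partial\sigma)$. The induction hypothesis for $(W,K'\setminus\{\sigma\})$ and for $(L_\sigma,\partial\sigma)$ gives $\delta(Y,W)\geq e$ and $\delta(Y\cap L_\sigma,L_\sigma)\geq e$. By \eqref{half} we can apply Corollary \ref{glue}, and $\delta(Y\cup L_\sigma,W)\geq e$.
\end{proof}

\section{Arithmetical rank and finite coverings}\label{sec:lower}

We keep the notation $L_\sigma$ and $Z(K)$, and identify $V$ with $k^N$.

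\begin{thm}\label{lower}
Suppose that $K$ has a connected covering of finite degree greater than one. Then, for every realization of $K$, the set $Z(K)$ is not the zero set of $N-3$ polynomials with coefficients in $\kbar$.
\end{thm}

The proof rests on purity for the \'etale fundamental group. Grothendieck proved it for complete intersections of dimension at least three \cite[Exp.~X, 3.4]{sga2}. It holds more generally for noetherian local rings of virtual dimension at least three (see \v{C}esnavi\v{c}ius and Scholze \cite{cesc}, where the result is summarized at the end of \S1.3). We need the following case. \emph{If $f_1,\dots,f_c$ lie in the maximal ideal of $\kbar[[x_1,\dots,x_N]]$ and $c\leq N-3$, then every finite \'etale covering of the punctured spectrum of $\kbar[[x_1,\dots,x_N]]/(f_1,\dots,f_c)$ is trivial.} The $f_i$ need not form a regular sequence.

\begin{proof}[Proof of Theorem \ref{lower}]
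Suppose that $Z(K)$ is the zero set of $f_1,\dots,f_{N-3}$, and let $T$ be the punctured spectrum of $\kbar[[x_1,\dots,x_N]]/(f_1,\dots,f_{N-3})$. For a non-empty face $\sigma$, the linear equations of $L_\sigma$ define an irreducible closed subset $T_\sigma\subset T$. These sets cover $T$. With $T_\emptyset=\emptyset$, we have $T_\sigma\cap T_\rho=T_{\sigma\cap\rho}$. So for each point $x\in T$ there is a smallest face $\sigma(x)$ with $x\in T_{\sigma(x)}$. The generic point $x$ of $T_\sigma$ has $\sigma(x)=\sigma$.

For a vertex $v$ of $K$ put
$$
O_v=\{x\in T:\ v\in\sigma(x)\}=T\setminus\bigcup_{v\notin\sigma}T_\sigma.
$$
The $O_v$ form an open cover of $T$ whose nerve is $K$. Each $O_v$ is connected. Indeed, it is the union of the irreducible sets $O_v\cap T_\sigma$ with $v\in\sigma$, and all of them contain the generic point of $T_{\{v\}}$.

Let $\widetilde K\to K$ be a connected covering of finite degree $d>1$. For each vertex $\tilde v$ over $v$ we take a copy of $O_v$. Whenever $\tilde v\tilde w$ is an edge of $\widetilde K$, we glue the two copies along $O_v\cap O_w$. Since edges and triangles lift uniquely, the cocycle condition holds. We obtain a scheme $\widetilde T\to T$ whose restriction to each $O_v$ is the trivial covering of degree $d$. Hence it is finite \'etale. It is connected, because $\widetilde K$ and all $O_v$ are connected. This contradicts purity.
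\end{proof}

\section{Finite coverings and algorithms}\label{sec:insep}

A \emph{quasi-identity} is an implication
$$
\varphi:\qquad u_1=v_1,\ \dots,\ u_r=v_r\ \Longrightarrow\ u=v
$$
between non-empty words in letters $a_1,\dots,a_m$. Let $\mathcal V$ be the set of quasi-identities which hold in all semigroups, and $\mathcal F$ the set of those which fail in some finite semigroup. By a theorem of Gurevich \cite{gurevich} (see also \cite{gule}), these sets are recursively inseparable. That is, \emph{no recursive set contains $\mathcal V$ and is disjoint from $\mathcal F$.}

\begin{thm}\label{insep}
There is an algorithm which assigns to each quasi-identity $\varphi$ a flag complex $K_\varphi$ of dimension at most $3$, with at least $30$ non-empty faces and with trivial reduced integral homology, such that
\begin{enumerate}
\item if $\varphi\in\mathcal V$, then $K_\varphi$ is contractible;
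\item if $\varphi\in\mathcal F$, then $K_\varphi$ has a connected covering of finite degree greater than one.
\end{enumerate}
\end{thm}

We pass twice from rings to groups. For an associative ring $R$ with unit, the Steinberg group $\St_5(R)$ has generators $x_{ij}(a)$, where $a\in R$ and $i\neq j$ lie in $\{1,\dots,5\}$. The relations are
$$
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jl}(b)]=x_{il}(ab)\quad(i\neq l),
$$
and $[x_{ij}(a),x_{lq}(b)]=1$ for $j\neq l$ and $i\neq q$. Sending $x_{ij}(a)$ to the corresponding elementary matrix gives a homomorphism to $\GL_5(R)$. We use two facts. First, $H_1(\St_5(R);\Z)=H_2(\St_5(R);\Z)=0$ \cite[\S5]{milnor}. Second, $\St_5(R)$ is finitely presented if $R$ is a finitely presented ring, by a theorem of Krsti\'c and McCool \cite{krmc}.

For rings with a fixed number of generators, the second fact is automatically effective. Let $F$ be the free ring on these generators. We fix once and for all a finite presentation of $\St_5(F)$ whose generators include the $x_{ij}(a)$, where $a$ is $1$ or a generator of $F$. The Steinberg relations allow us to compute a word for $x_{ij}(a)$ for any $a\in F$. They also show that the normal closure of $x_{12}(a)$ contains all $x_{ij}(bac)$. Hence adding the relators $x_{12}(a_1),\dots,x_{12}(a_r)$ gives a presentation of $\St_5(F/(a_1,\dots,a_r))$.

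\begin{prop}\label{groups}
From $\varphi$ one can compute a finite presentation of a group $\Gamma$ with $H_1(\Gamma;\Z)=H_2(\Gamma;\Z)=0$, such that $\Gamma$ is trivial if $\varphi\in\mathcal V$, and has a non-trivial finite quotient if $\varphi\in\mathcal F$.
\end{prop}

\begin{proof}
Let $F=\Z\langle \pi,s,t\rangle$ be a free ring. For a word $u$, let $\bar u\in F$ be obtained by substituting $\pi s^it\pi$ for $a_i$. We put
$$
A=F/(\bar u_1-\bar v_1,\dots,\bar u_r-\bar v_r),\qquad G=\St_5(A),\qquad w=x_{12}(\bar u-\bar v).
$$
Let $B$ be the ring obtained from the group ring $\Z[G]$ by freely adjoining four non-commuting elements $y_1,z_1,y_2,z_2$ and imposing the relation
\begin{equation}\label{full}
y_1(w-1)z_1+y_2(w-1)z_2=1.
\end{equation}
Finally, let $\Gamma=\St_5(B)$. We can compute presentations of $G$, and then of $B$, whose numbers of generators do not depend on $\varphi$. Hence we can compute a presentation of $\Gamma$.

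If $\varphi\in\mathcal V$, then $\bar u=\bar v$ in $A$. So $w=1$, $B=0$ and $\Gamma=1$.

Suppose that $\varphi$ fails for elements $a_1,\dots,a_m$ of a finite semigroup. Adjoin a unit to the semigroup and let $M$ be its algebra over $\F_2$. The semigroup acts faithfully on $M$ by left multiplication. We let $F$ act on $\bigoplus_{i\in\Z/m}M$ as follows.
\begin{itemize}
\item The element $\pi$ is the projection onto the summand $0$.
\item The element $s$ maps the summand $i$ identically onto the summand $i-1$.
\item The element $t$ maps $x$ in the summand $0$ to $(a_ix)_{i}$, and it kills the other summands.
\end{itemize}
Then $\pi s^it\pi$ acts as $a_i$ on the summand $0$ and as zero on the others. We obtain a homomorphism from $A$ to a finite ring in which $\bar u\neq\bar v$. Passing to elementary matrices gives a homomorphism from $G$ to a finite group $H$ in which $w$ survives.

Let $d=|H|$. The element $w$ permutes the basis of $\F_2[H]$ without fixed points. So $w-1$ has rank at least $\lceil d/2\rceil$ on $\F_2[H]$. The identity is a sum of two endomorphisms of rank at most $\lceil d/2\rceil$, and each of them can be written as $y(w-1)z$. Hence \eqref{full} can be solved in the matrix ring $M_d(\F_2)$. We obtain a unital homomorphism $B\to M_d(\F_2)$, and thus a non-trivial homomorphism $\Gamma\to\GL_{5d}(\F_2)$.
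\end{proof}

The passage from such groups to acyclic complexes goes back to Novikov (see \cite{vkf}).

\begin{proof}[Proof of Theorem \ref{insep}]
Let $X$ be the presentation complex of $\Gamma$. Then $H_1(X)=0$ and $H_2(X)$ is free abelian. Since $H_2(\Gamma)=0$, Hopf's theorem shows that $\pi_2(X)\to H_2(X)$ is onto. Attaching $3$-cells along a basis of $H_2(X)$ gives a finite acyclic CW-complex with fundamental group $\Gamma$. It is homotopy equivalent to a simplicial complex of dimension at most $3$. After attaching a long path and subdividing barycentrically, this complex is flag and has at least $30$ non-empty faces.

To find such a complex, we enumerate all acyclic flag complexes of dimension at most $3$ with at least $30$ non-empty faces. Simultaneously we enumerate all finite sequences of Tietze transformations of their edge path presentations. We stop when the given presentation of $\Gamma$ appears. By the first paragraph this happens, and we let $K_\varphi$ be the complex found. A simply connected acyclic complex is contractible, so (1) and (2) follow from Proposition \ref{groups}.
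\end{proof}

\section{Edge ideals}\label{sec:edge}

Let $k$ be any field. For a finite graph $G$ with $N$ vertices, we consider $I(G)$ as an ideal of $k[x_1,\dots,x_N]$.

\begin{thm}\label{mainedge}
There is no recursive function $a$ from finite graphs to integers such that, for all $G$,
$$
\ara I(G)-N^{1/3}\ \leq\ a(G)\ \leq\ \arah I(G)+N^{1/3}.
$$
In particular, neither $\ara I(G)$ nor $\arah I(G)$ is computable.
\end{thm}

The graphs in the proof do not depend on $k$. For a quasi-identity $\varphi$ and $e\geq3$, let $n=2e(e+1)$ and let $f$ be the number of non-empty faces of $K_\varphi$. We define a graph $G(\varphi,e)$ with $N=nf$ vertices. The vertices are the pairs $(\tau,i)$, where $\tau$ is a non-empty face of $K_\varphi$ and $1\leq i\leq n$. Two vertices $(\tau,i)$ and $(\tau',i')$ are adjacent if $\tau\cup\tau'\notin K_\varphi$.

\begin{prop}\label{dichotomy}
Let $I$ be the edge ideal of $G(\varphi,e)$. If $\varphi\in\mathcal V$, then $\arah I\leq N-e$. If $\varphi\in\mathcal F$, then $\ara I\geq N-2$, and this remains true over $\kbar$.
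\end{prop}

\begin{proof}
Let $X_\tau\subset k^N$ be spanned by the coordinate vectors with index $(\tau,i)$, $1\leq i\leq n$. Condition (R1) is clear. Condition (R2) holds because $2(2^{|\sigma|}-1)\leq30\leq f$. So we have an $n$-realization of $K_\varphi$. Since $K_\varphi$ is flag, a set of vertices of the graph is independent exactly if the union of the corresponding faces $\tau$ is a face. Hence the zero set of $I$ is $Z(K_\varphi)$. The claim now follows from Theorems \ref{insep}, \ref{upper} and \ref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainedge}]
Suppose that $a$ exists. Given $\varphi$, we compute $K_\varphi$ and the least $e\geq3$ with $e-2>2N^{1/3}$. Such an $e$ exists, since $N=2e(e+1)f$. Let $G=G(\varphi,e)$. By Proposition \ref{dichotomy}, if $\varphi\in\mathcal V$ then
$$
a(G)\leq N-e+N^{1/3}<N-2-N^{1/3},
$$
and if $\varphi\in\mathcal F$ then $a(G)\geq N-2-N^{1/3}$. So the set of all $\varphi$ with $a(G)<N-2-N^{1/3}$ is recursive, contains $\mathcal V$ and is disjoint from $\mathcal F$. This contradicts Gurevich's theorem.
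\end{proof}

\begin{cor}\label{maindegree}
There is no recursive function $D$ such that every edge ideal $I$ in $N$ variables is generated up to radical by $\ara I$ polynomials of degree at most $D(N)$. The same holds for $\arah I$ and forms.
\end{cor}

\begin{proof}
Suppose that $D$ exists, and let $I$ be the edge ideal of $G(\varphi,3)$. Consider the statement that the zero set of $I$ is the zero set of $N-3$ polynomials over $\kbar$ of degree at most $D(N)$. This is a first order sentence in the theory of algebraically closed fields of the given characteristic, so its truth can be decided. By Proposition \ref{dichotomy}, it is true for $\varphi\in\mathcal V$ and false for $\varphi\in\mathcal F$. Again this contradicts Gurevich's theorem.
\end{proof}

\begin{rem}
Depth does not distinguish the two cases of Proposition \ref{dichotomy}. The ring $R=k[x_1,\dots,x_N]/I$ is the Stanley--Reisner algebra of the independence complex of $G(\varphi,e)$. By the criterion of Hochster and Reisner (see \cite{munkres} or \cite[Theorem 7.1]{notbohm}), $\depth R\geq n$ if the link of each face $F$ has trivial reduced cohomology over $k$ in degrees at most $n-|F|-2$.

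For $|F|\geq n$ there is nothing to check. If $0<|F|<n$, we can choose $(\tau,i)\in F$ and $(\tau,i')\notin F$, and the link is a cone with apex $(\tau,i')$. For $F=\emptyset$, we embed $K_\varphi$ by $v\mapsto(\{v\},1)$. Sending $(\tau,i)$ to a vertex of $\tau$ gives a retraction which is contiguous to the identity. So the independence complex is homotopy equivalent to $K_\varphi$ and hence acyclic. Thus $R$ has projective dimension at most $N-2e(e+1)$ for every $\varphi$ and every field, while $\ara I\geq N-2$ for $\varphi\in\mathcal F$.
\end{rem}

\section{Subspace arrangements in a fixed space}\label{sec:fixed}

In this section $k$ is the algebraic closure of a prime field. So elements of $k$, and linear subspaces over $k$, can serve as input for an algorithm.

\begin{thm}\label{mainfixed}
No algorithm decides whether a given finite union of linear subspaces of $\bP^{719}_k$ is the set-theoretic intersection of $717$ hypersurfaces.
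\end{thm}

\begin{proof}
Let $e=3$, $n=24$ and $N=720$. Any $720$ distinct vectors of the form $(1,\xi,\dots,\xi^{719})$ with $\xi\in k$ are linearly independent. Given $\varphi$, we choose pairwise disjoint sets of $24$ such vectors, one for each non-empty face $\tau$ of $K_\varphi$, and we let $X_\tau$ be their span. A face of $K_\varphi$ has at most $15$ non-empty faces, and $2\cdot15\cdot24=720$. Hence (R1) and (R2) hold.

By Theorems \ref{insep}, \ref{upper} and \ref{lower}, the cone $Z(K_\varphi)\subset k^{720}$ is defined by $717$ forms if $\varphi\in\mathcal V$, and it is not if $\varphi\in\mathcal F$. An algorithm as in the statement would therefore separate $\mathcal V$ from $\mathcal F$.
\end{proof}

\begin{rem}
We have not tried to make the number $719$ small. Our arrangements have dimension much larger than $e$, and the proof of Theorem \ref{upper} uses this room. So our results do not settle whether it is decidable that an algebraic set is a set-theoretic complete intersection.
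\end{rem}

\end{document}
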